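\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,mathtools,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\err}{\mathfrak{r}}
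\newcommand{\SO}{\mathrm{SO}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}

\title[Transport noise prevents shocks]{Transport noise prevents shock formation in the compressible Euler equations and other hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60H50; Secondary 60H15, 35L60, 35L67, 35Q31}
\keywords{Regularization by noise, transport noise, compressible Euler equations, shock formation, state-dependent intensity, corrected energy}

\begin{document}

\begin{abstract}
We show that Stratonovich transport noise can prevent the formation of shocks. We consider symmetrizable quasilinear hyperbolic systems of constant multiplicity on $\R^d$, $d\ge2$, transported by random rigid rotations. The intensity of the noise is either prescribed or a function of a high-order energy of the solution. This energy has no martingale part, so concave Lyapunov functions give no gain. We correct it instead by a pseudodifferential quadratic form, whose symbol approximately solves a matrix cell problem on the rotation group. For each system there is a single feedback intensity under which every smooth initial state, of any size, has a global smooth solution almost surely. A large constant intensity delays singularities past any given time with high probability, and a growing deterministic intensity removes them with high probability. The results apply to the full compressible Euler equations, where the noise conserves mass, momentum, energy and entropy path by path. For these equations we also prove that no deterministic intensity gives the almost sure statement.
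\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Background and motivation}
Smooth solutions of quasilinear hyperbolic systems typically break down in finite time \cite{Lax,Majda}. For the multidimensional compressible Euler equations, breakdown was proved by Sideris \cite{Sid}, and shocks are known to form from open sets of smooth data \cite{Chr,BSV}. Shock formation is therefore a demanding test for regularization by noise: the singularity is stable, and the equation has no dissipation for the noise to enhance.

The perturbation of greatest interest in fluid mechanics is transport noise, which respects the conservation laws of the equation. It restores uniqueness and prevents singularities for linear transport equations \cite{FGP,FF}. Flandoli, Gubinelli and Priola \cite{FGP} raised the question of nonlinear equations and observed that their spatially constant noise merely translates the solution; see also \cite{Fla}. For the one-dimensional Burgers equation, shocks have been shown to form under nonconstant transport noise too \cite{ABT}. The regularization results for scalar conservation laws in \cite{GM,GS} concern entropy solutions, which may be discontinuous.

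For parabolic equations much more is known. Small-scale transport noise delays or suppresses blow-up with high probability \cite{FL,FGL}, and Agresti \cite{Agr} recently proved this for the three-dimensional Navier--Stokes equations in velocity form. These arguments use the viscous term. For the incompressible Euler equations, Jiao and Romito \cite{JR} delay blow-up by replacing transport noise with a pseudo-transport noise. Compressible fluids with transport or pseudodifferential noise are studied in \cite{BFHZ,KTW}. We know of no published result in which transport noise prevents, or even delays, the breakdown of classical solutions in inviscid gas dynamics.

We prove that it can do both in every dimension $d\ge2$. Our starting point is the mechanism that Chen and Gao \cite{CG} use for Hamiltonian transport equations. There the noise intensity is a function of the size of the state, chosen so that the second-order term in It\^o's formula offsets the production of high-order energy. Their noise is a radial It\^o noise and does not conserve energy. We adapt the mechanism to a conservative noise.

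\subsection{The stochastic model and its geometric input}
Let $X_\alpha$, $1\le\alpha\le d(d-1)/2$, be the matrices $e_i\otimes e_j-e_j\otimes e_i$ with $i<j$. The fields $x\mapsto X_\alpha x$ are the infinitesimal rotations of $\R^d$, and they are divergence free. Put $T_\alpha=(X_\alpha x)\cdot\nabla$. For $U(t,x)\in\R^m$ we consider
\begin{equation}\label{eq:main}
\dd U+\sum_{i=1}^dA_i(U)\partial_iU\dd t+a_t\sum_\alpha T_\alpha U\circ\dd W^\alpha_t=0,
\qquad a_t=\psi\bigl(t,\cE(U(t))\bigr).
\end{equation}
The $W^\alpha$ are independent real Brownian motions, one in the plane and three in space. The functional $\cE$ is the usual symmetrized $H^s$ energy, defined in \eqref{eq:E}. We speak of a \emph{feedback} intensity when $\psi$ does not depend on $t$, and of a \emph{prescribed} intensity when it depends on $t$ only. In the second case the noise is linear.

The main example is a gas with density $\rho$, velocity $u$, specific entropy $\varsigma$ and pressure $P(\rho,\varsigma)$:
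\begin{equation}\label{eq:euler}
\begin{aligned}
\dd\rho+\Div(\rho u)\dd t+a_t\textstyle\sum_\alpha T_\alpha\rho\circ\dd W^\alpha_t&=0,\\
\dd(\rho u)+[\Div(\rho u\otimes u)+\nabla P]\dd t+a_t\textstyle\sum_\alpha T_\alpha(\rho u)\circ\dd W^\alpha_t&=0,\\
\dd(\rho\varsigma)+\Div(\rho\varsigma u)\dd t+a_t\textstyle\sum_\alpha T_\alpha(\rho\varsigma)\circ\dd W^\alpha_t&=0.
\end{aligned}
\end{equation}
The noise enters the mass and momentum equations as in \cite{BFHZ}. It moves points without rotating the velocity vector, so it is not a symmetry of the Euler equations.

The noise generates a random rotation $O_t\in\SO(d)$, and $w(t,y)=U(t,O_ty)$ solves
\begin{equation}\label{eq:w}
\partial_tw+\sum_{i,j}(O_t)_{ij}A_i(w)\partial_jw=0.
\end{equation}
We use two geometric facts. Rotations preserve $\cE$, so a strong noise does not itself create gradients. Also, each entry $O_{ij}$ is an eigenfunction of the Laplacian on $\SO(d)$ with nonzero eigenvalue.

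\subsection{Analytical strategy and the corrected energy}
The proof has three steps. First, we compute the production of high-order energy. With $V$ the symmetrized vector of $s$th derivatives of $w$,
\begin{equation}\label{eq:intro-production}
\frac{\mathrm d}{\mathrm dt}\cE=\ip{Q(w,\nabla w,O_t)V}{V}_{L^2}+\text{lower-order terms},
\end{equation}
and the right side is linear in $O_t$. There is no martingale in \eqref{eq:intro-production}, so the concave energy of \cite{CG} gains nothing. The production does have mean zero over $\SO(d)$. We therefore let the It\^o term act on a small correction to $\cE$.

Second, we construct the correction. The obvious choice is a multiple of $a^{-2}\ip{QV}{V}$. For a system this loses a derivative, because $Q$ does not commute with the principal symbol $B$ of the equation for $V$. The resulting error at frequency $\xi$ has size $|\xi|/a^2$, which is unbounded however strong the noise is. We use a symbol $\chi$ that depends on $\eta=\xi/a^2$ and satisfies
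\begin{equation}\label{eq:intro-cell}
\sL\chi+i[B(\eta),\chi]+Q\approx0\qquad\text{uniformly in }\eta\in\R^d,
\end{equation}
where $\sL$ generates Brownian motion on $\SO(d)$. The commutator is skew-adjoint and drops out of the basic estimate for \eqref{eq:intro-cell}. For large $\eta$ we solve the equation among matrices that commute with $B$, and remove the other blocks by a term of order $-1$. This is the only use of constant multiplicity.

Third, the corrected energy shows that $\cE$ is almost constant over a unit of time if the intensity is large compared with a function of $\cE$. A feedback intensity enforces this condition at every level, and the Borel--Cantelli lemma excludes explosion.

\subsection{Main results and organization}
Throughout, the system is symmetrizable with constant multiplicities (Assumption~\ref{ass:hyp}), and the data belong to every Sobolev space.

\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
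\item \emph{Almost sure global regularity.}
Theorem~\ref{thm:feedback} gives one smooth feedback intensity for which \eqref{eq:main} has a unique global smooth solution almost surely, for every initial state. The noise may be switched off below any given energy level.

\item \emph{Linear noise.}
Given $K,T,\delta>0$, every sufficiently large constant intensity keeps solutions with $\cE(U_0)\le K$ smooth on $[0,T]$ with probability at least $1-\delta$. A suitable increasing deterministic intensity does the same on $[0,\infty)$. See Theorem~\ref{thm:linear}.

\item \emph{Gas dynamics.}
Proposition~\ref{prop:euler} applies both results to \eqref{eq:euler}, for every smooth pressure law with $\partial_\rho P>0$. Shocks, implosion and vacuum are all excluded, without smallness or symmetry assumptions.

\item \emph{Necessity of the feedback.}
Proposition~\ref{prop:sideris} gives data for \eqref{eq:euler} that break down with positive probability under every prescribed intensity. Proposition~\ref{prop:burgers} shows that, for the Burgers equation, a constant intensity leads to breakdown almost surely. Thus, within our class of systems, the feedback in (i) and the time dependence in the global part of (ii) cannot be dropped.
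\end{enumerate}

Non-explosion by a state-dependent intensity was developed for fluid equations in \cite{TW,BMX,Bag,CG}, with noises that change the size of the state. We take this idea from those works, together with the use of a strong norm for bounds and a weaker norm for stability. Other ingredients also have precedents. Random rotations stabilize linear systems in \cite{ACW}. A deterministic Coriolis force prevents breakdown of planar pressureless flow below a threshold \cite{LT} and prolongs the life of flows with pressure \cite{CT}. Perturbed Lyapunov functions go back to \cite{BP}, modified energies for quasilinear equations appear in \cite{HITW}, and the removal of off-diagonal blocks is the decoupling of \cite{Tay}. The new step is the solution of \eqref{eq:intro-cell} uniformly in frequency, which lets the averaging proceed with no loss of derivatives.

Two questions remain open here. We do not treat characteristics of variable multiplicity, which occur in magnetohydrodynamics. We also do not decide whether, for the particular system \eqref{eq:euler}, a constant intensity gives global solutions with high probability.

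Section~\ref{sec:local} contains the local theory and the energy identity. Section~\ref{sec:corrector} constructs the corrected energy, and Section~\ref{sec:global} proves the main theorems. The models are treated in Section~\ref{sec:models} and the obstructions in Appendix~\ref{sec:obstruction}.

\section{Well-posedness}\label{sec:local}
This section fixes the class of systems, reduces \eqref{eq:main} to \eqref{eq:w}, and constructs maximal solutions. It ends with the precise form of \eqref{eq:intro-production}.

\subsection{Phase spaces and assumptions}
Let $d\ge2$. We write $\norm{f}_k=\norm{(I-\Delta)^{k/2}f}_{L^2(\R^d)}$ and $H^\infty=\bigcap_kH^k$. The bracket $\ip{\cdot}{\cdot}_k$ is the inner product of $H^k$, and we omit the index when $k=0$. The Brownian motions are defined on a filtered probability space satisfying the usual conditions. Let $A_i\in C^\infty(\R^m;\R^{m\times m})$ and $A(z,\xi)=\sum_i\xi_iA_i(z)$.

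\begin{assumption}[Hyperbolic structure]\label{ass:hyp}
The following conditions hold.
\begin{enumerate}[label=\textup{(H\arabic*)},leftmargin=*]
\item There is a smooth, symmetric, positive definite matrix $S(z)$, $z\in\R^m$, such that every $S(z)A_i(z)$ is symmetric.
\item The number of distinct eigenvalues of $A(z,\xi)$ is the same for all $z\in\R^m$ and $\xi\ne0$.
\end{enumerate}
\end{assumption}

The eigenvalues are then real and semisimple. They and their spectral projections are smooth on $\R^m\times(\R^d\setminus\{0\})$. No growth condition in $z$ is imposed. A change of unknown therefore covers any state space diffeomorphic to $\R^m$ and any constant state at infinity.

Fix an integer $s>d/2+3$. For $I=(i_1,\dots,i_s)\in\{1,\dots,d\}^s$ let $\partial_I=\partial_{i_1}\cdots\partial_{i_s}$, and define
\begin{equation}\label{eq:E}
\cE(U)=\norm{U}_{s-1}^2+\sum_I\int_{\R^d}S(U)\partial_IU\cdot\partial_IU\dd x .
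\end{equation}
The first term controls $\norm{U}_{L^\infty}$. Hence $\cE$ and $\norm{\cdot}_s$ have the same bounded sets, and $\cE$ is Lipschitz on bounded subsets of $H^s$. Since the sum runs over ordered tuples,
\begin{equation}\label{eq:invariance}
\cE(U(O\,\cdot))=\cE(U),\qquad O\in\SO(d).
\end{equation}
We denote by $C_K$ any constant that depends only on the system, on $s$, and on an upper bound $K$ for the energy.

Let $\psi:[0,\infty)^2\to[0,\infty)$ be locally Lipschitz. By \eqref{eq:invariance}, the intensity is constant along the flows of the $T_\alpha$, so it contributes no term to the Stratonovich correction.

\begin{definition}[Smooth solution]\label{def:solution}
Let $U_0\in H^\infty$ and let $\tau>0$ be a stopping time. A smooth solution on $[0,\tau)$ is an adapted process $U$, with paths continuous in every $H^k$, such that $U(0)=U_0$ and, at every $x\in\R^d$,
\begin{equation}\label{eq:ito}
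\dd U=\Bigl[-\sum_iA_i(U)\partial_iU+\frac{a_t^2}2\sum_\alpha T_\alpha^2U\Bigr]\dd t-a_t\sum_\alpha T_\alpha U\dd W_t^\alpha,
\end{equation}
where $a_t=\psi(t,\cE(U(t)))$.
\end{definition}

For functions on $\SO(d)$ put
\[
Y_\alpha f(O)=\frac{\mathrm d}{\mathrm d\theta}\Big|_{\theta=0}f(e^{\theta X_\alpha}O),\qquad
\sL=\frac12\sum_\alpha Y_\alpha^2,\qquad \kappa=\frac{d-1}2 .
\]
The $Y_\alpha$ are skew-adjoint for the Haar probability measure, and $\sL$ is a multiple of the Laplace--Beltrami operator. Since $\sum_\alpha X_\alpha^2=-(d-1)I$,
\begin{equation}\label{eq:eigen}
\sL O_{ij}=-\kappa O_{ij}.
\end{equation}
For a continuous adapted process $a$, the linear equation
\begin{equation}\label{eq:O}
\dd O_t=a_t\sum_\alpha X_\alpha O_t\dd W_t^\alpha-\kappa a_t^2O_t\dd t,\qquad O_0=I,
\end{equation}
has a unique solution. It takes values in $\SO(d)$, and for smooth $f$,
\begin{equation}\label{eq:itoO}
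\dd f(O_t)=a_t^2\sL f(O_t)\dd t+a_t\sum_\alpha Y_\alpha f(O_t)\dd W^\alpha_t .
\end{equation}

\subsection{Local well-posedness}
We use the classical theory of symmetric hyperbolic systems \cite{Kato}, \cite[Chapter~2]{Majda} in the following form. For each $M$ there is $T_0(M)>0$, nonincreasing in $M$, with this property. If $O$ is a continuous matrix path with entries in $[-1,1]$, and $w_0\in H^\infty$ satisfies $\norm{w_0}_s\le M$, then \eqref{eq:w} has a unique solution $w[O]\in C^1([0,T_0];H^\infty)$. For $k\ge s$, its $H^k$ norm is bounded in terms of $k$, $M$ and $\norm{w_0}_k$. These bounds are uniform in $O$ because the symmetrizer does not depend on $O$.

The first theorem couples this theory to the equation for the rotation.

\begin{theorem}[Local well-posedness]\label{thm:local}
Under \textup{(H1)}, every $U_0\in H^\infty$ has a pathwise unique maximal smooth solution $(U,\tau^*)$, and
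\begin{equation}\label{eq:alternative}
\limsup_{t\uparrow\tau^*}\cE(U(t))=\infty\qquad\text{almost surely on }\{\tau^*<\infty\}.
\end{equation}
If $O$ solves \eqref{eq:O}, then $w(t,y)=U(t,O_ty)$ belongs to $C^1([0,\tau^*);H^\infty)$ and solves \eqref{eq:w}.
\end{theorem}

\begin{proof}
\emph{Step 1: the rotating frame.}
Let $U$ be a smooth solution and apply the It\^o--Wentzell formula to $U(t,O_ty)$. The martingale terms cancel. The second-order terms coming from \eqref{eq:ito}, from the motion of $O_ty$, and from their covariation are $a_t^2\sum_\alpha T_\alpha^2U\dd t$ multiplied by $\frac12$, $\frac12$ and $-1$. They cancel as well. Since $(\partial_iU)(t,O_ty)=\sum_j(O_t)_{ij}\partial_jw(t,y)$, we obtain \eqref{eq:w}.

Conversely, let $(w,O)$ be an adapted solution of \eqref{eq:w} and \eqref{eq:O} with $a_t=\psi(t,\cE(w(t)))$. Then \eqref{eq:itoO} and \eqref{eq:invariance} show that $U(t,x)=w(t,O_t^{\mathsf T}x)$ is a smooth solution. It is therefore enough to solve for $(w,O)$.

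\emph{Step 2: stability in the weaker norm.}
Take two paths $O,O'$ as above, and let $w,w'$ be the solutions with initial value $U_0$. The difference $v=w-w'$ satisfies
\[
\partial_tv+\sum_{i,j}O_{ij}A_i(w)\partial_jv
=\sum_{i,j}\bigl[O'_{ij}A_i(w')-O_{ij}A_i(w)\bigr]\partial_jw'.
\]
By the $H^{s+1}$ bound on $w'$, the right side has $H^s$ norm at most $C(|O-O'|+\norm{v}_s)$. The linear energy estimate in $H^s$ and Gronwall's lemma give
\begin{equation}\label{eq:stability}
\norm{w(t)-w'(t)}_s\le C\sup_{r\le t}|O_r-O'_r|,\qquad t\le T_0 .
\end{equation}

\emph{Step 3: the equation for the rotation.}
For a continuous matrix path $O$, let $\widetilde O$ be obtained by clipping its entries to $[-1,1]$. On the right side of \eqref{eq:O}, replace $O_t$ by $\widetilde O_t$ and $a_t$ by $\psi(t,\cE(w[\widetilde O](t)))$. By \eqref{eq:stability}, the new coefficients are bounded, nonanticipative, and Lipschitz in the supremum norm. This equation has a unique strong solution on $[0,T_0]$; see \cite[Chapter~V]{Pro}.

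Now fix the resulting process $a$. The solution of the linear equation \eqref{eq:O} is orthogonal, so it also solves the clipped equation with this $a$. The two solutions coincide by uniqueness, and the clipping has no effect.

\emph{Step 4: continuation.}
Restart at the stopping times $t_{n+1}=t_n+T_0(\norm{w(t_n)}_s)$, working separately on events where $\norm{w(t_n)}_{s+1}$ is bounded. This gives a unique solution up to $\tau^*=\lim_nt_n$. If $\tau^*<\infty$, the increments tend to zero, so $\norm{w(t_n)}_s\to\infty$. This proves maximality and \eqref{eq:alternative}.
\end{proof}

\subsection{The high-order energy identity}
Put $N=md^s$ and $\J=\R^m\times\R^{m\times d}$. We write points of $\J$ as $p=(z,z')$. To a function $w$ we associate
\[
p_w=(w,\nabla w):\R^d\to\J,\qquad V=\bigl(S(w)^{1/2}\partial_Iw\bigr)_I:\R^d\to\R^N,
\]
so that $\cE(w)=\norm{w}_{s-1}^2+\norm{V}_0^2$. Let $B(z,O,\eta)=\sum_j\eta_jB_j(z,O)$ be the $N\times N$ matrix that acts on each of the $d^s$ blocks as
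\begin{equation}\label{eq:B}
S(z)^{1/2}A(z,O\eta)S(z)^{-1/2}.
\end{equation}
It is symmetric by (H1). Set $\cB=\sum_jB_j(w,O)\partial_j$ and $\cE_t=\cE(w(t))=\cE(U(t))$.

The next lemma separates the production into a top-order quadratic form and terms whose coefficients are Lipschitz in time.

\begin{lemma}[Energy production]\label{lem:production}
There are functionals $F_{ij}:H^\infty\to\R$ and a smooth map $Q:\J\times\SO(d)\to\R^{N\times N}$, linear in the entries of $O$, such that
\begin{equation}\label{eq:production}
\frac{\mathrm d\cE_t}{\mathrm dt}=\sum_{i,j}(O_t)_{ij}F_{ij}(w)+\ip{Q(p_w,O_t)V}{V}.
\end{equation}
On a time interval where $\cE_t\le K$, the functions $t\mapsto F_{ij}(w(t))$ are bounded by $C_K$ and are $C_K$-Lipschitz, and
\begin{equation}\label{eq:bounds}
\Bigl|\frac{\mathrm d\cE_t}{\mathrm dt}\Bigr|+\norm{\partial_tV+\cB V}_0+\norm{p_w}_{W^{1,\infty}}+\norm{\partial_tp_w}_{L^\infty}\le C_K .
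\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the differentiated equation.}
Each component of $\partial_I(A_i(w)\partial_jw)-A_i(w)\partial_j\partial_Iw$ is a sum of terms
\begin{equation}\label{eq:monomial}
f(w)\,\partial^{\beta_1}w^{n_1}\cdots\partial^{\beta_k}w^{n_k},\qquad
k\ge2,\quad|\beta_l|\ge1,\quad\textstyle\sum_l|\beta_l|=s+1,
\end{equation}
with $f$ smooth. If one factor has order $s$, then $k=2$ and the other factor has order one. Such a term is linear in $V$, with a coefficient that is a smooth function of $p_w$. Multiplying the equation for $\partial_Iw$ by $S(w)^{1/2}$ produces further terms of this type, which by \eqref{eq:w} are linear in $O$. Hence
\begin{equation}\label{eq:V}
\partial_tV+\cB V=\sum_{i,j}O_{ij}\bigl(C_{ij}(p_w)V+R_{ij}(w)\bigr).
\end{equation}
Here the $C_{ij}$ are smooth, and the $R_{ij}$ consist of terms \eqref{eq:monomial} with every $|\beta_l|\le s-1$.

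\emph{Step 2: the remainder.}
In such a term, factors of order at most two are bounded in $L^2\cap L^\infty$ by $C\norm{w}_{s-1}$, because $s-3>d/2$. The other factors are derivatives of $\nabla^2w$. Their orders, counted from $\nabla^2w$, add up to at most $s-3$, whether there is one such factor or several. The Moser product inequality for $\nabla^2w\in H^{s-3}$ now shows that the product of derivatives in \eqref{eq:monomial} is a bounded multilinear map from $(H^{s-1})^k$ to $L^2$. With Leibniz's rule this gives, for $\cE(w),\cE(w')\le K$,
\begin{equation}\label{eq:R}
\norm{R_{ij}(w)}_1\le C_K,\qquad\norm{R_{ij}(w)-R_{ij}(w')}_0\le C_K\norm{w-w'}_{s-1}.
\end{equation}

\emph{Step 3: the identity.}
Pair \eqref{eq:w} with $2w$ in $H^{s-1}$ and \eqref{eq:V} with $2V$ in $L^2$. Since the $B_j$ are symmetric, we obtain \eqref{eq:production} with
\begin{align*}
Q(p_w,O)&=\sum_j\partial_j[B_j(w,O)]+2\sum_{i,j}O_{ij}C_{ij}(p_w),\\
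F_{ij}(w)&=-2\ip{w}{A_i(w)\partial_jw}_{s-1}+2\ip{R_{ij}(w)}{V}.
\end{align*}
Equation \eqref{eq:w} gives $\norm{\partial_tw}_{s-1}\le C_K$, and \eqref{eq:bounds} follows.

For the Lipschitz bound it now suffices to show that $|F_{ij}(w)-F_{ij}(w')|\le C_K\norm{w-w'}_{s-1}$. The difference of the first terms is at most
\[
2\norm{w-w'}_{s-1}\norm{A_i(w)\partial_jw}_{s-1}
+2\norm{w'}_s\norm{A_i(w)\partial_jw-A_i(w')\partial_jw'}_{s-2}.
\]
For the second terms use \eqref{eq:R} and $\norm{V-V'}_{-1}\le C_K\norm{w-w'}_{s-1}$.
\end{proof}

\section{The corrected energy}\label{sec:corrector}
We now show that a strong noise makes $\cE_t$ vary slowly. We first record three operator bounds, then solve the cell problem, and finally apply It\^o's formula.

Fix $K\ge1$ throughout this section. When $\cE(w)\le K$, the function $p_w$ takes values in a fixed ball of $\J$. We multiply $Q$ by a smooth, compactly supported function of $p$ that equals one on this ball. This does not affect \eqref{eq:production}.

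\subsection{Symbols and operator bounds}
Matrices carry the Frobenius inner product $(\cdot,\cdot)$ and norm $|\cdot|$. Let $\cS$ be the class of smooth maps $\chi:\J\times\SO(d)\times\R^d\to\C^{N\times N}$ that vanish for $p$ outside a compact set and satisfy
\[
|\partial_\eta^\beta\chi(p,O,\eta)|\le C_\beta(1+|\eta|)^{-|\beta|}
\]
for every $\beta$, with bounds of the same form for all derivatives in $p$ and $O$. For $w\in H^\infty$, $O\in\SO(d)$ and $0<g\le1$, define
\begin{equation}\label{eq:Op}
\Op(\chi)f(y)=(2\pi)^{-d}\int_{\R^d}e^{iy\cdot\xi}\chi(p_w(y),O,g\xi)\widehat f(\xi)\dd\xi .
\end{equation}

The following bounds are of a standard semiclassical type. We prove them to show that they depend on $w$ only through $K$.

\begin{lemma}[Operator bounds]\label{lem:op}
Let $\chi\in\cS$. There is $C=C(K,\chi)$ such that, for $\cE(w)\le K$, $O\in\SO(d)$ and $0<g\le1$,
\begin{align}
\norm{\Op(\chi)}_{L^2\to L^2}&\le C,\label{eq:op1}\\
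\norm{\Op(\chi)}_{L^2\to L^2}&\le2\sup|\chi|+C\sqrt g.\label{eq:op2}
\end{align}
If also $[B,\chi]\in\cS$, then for $f\in H^1$,
\begin{equation}\label{eq:op3}
\bigl\|[\cB,\Op(\chi)]f-g^{-1}\Op(i[B,\chi])f\bigr\|_0\le C\norm{f}_0 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: scalar commutators.}
For a multiplier $M$ put $|M|_*=\sup_\eta(|M|+(1+|\eta|)|\nabla M|)$. Then
\[
|M(g\xi)-M(g\xi')|\le g|M|_*|\xi-\xi'|,\qquad
|M(g\xi)-M(g\xi')|\,|\xi'|\le4|M|_*|\xi-\xi'|.
\]
For the second bound, use the mean value theorem if $|\xi-\xi'|\le|\xi'|/2$ and the bound on $M$ otherwise. Let $b$ be a constant plus a function in $H^{s-1}$, and let $D=-i\nabla$. Since $\norm{\widehat{\nabla b}}_{L^1}\le C\norm{\nabla b}_{s-2}$, Young's inequality in frequency gives
\begin{equation}\label{eq:comm}
g^{-1}\norm{[M(gD),b]}_{L^2\to L^2}+\norm{[M(gD),b]\partial_j}_{L^2\to L^2}\le C|M|_*\norm{\nabla b}_{s-2}.
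\end{equation}

\emph{Step 2: norms.}
By Fourier inversion in $p$, write $\chi=\int e^{i\zeta\cdot p}\chi_\zeta(O,\eta)\dd\zeta$. The quantity $|\chi_\zeta|_*$ decreases faster than any power of $|\zeta|$, uniformly in $O$, and
\begin{equation}\label{eq:expansion}
\Op(\chi)=\int e^{i\zeta\cdot p_w}\chi_\zeta(O,gD)\dd\zeta .
\end{equation}
This proves \eqref{eq:op1}. Moreover, $\norm{\nabla e^{i\zeta\cdot p_w}}_{s-2}\le C_K(1+|\zeta|)^{s-1}$. By \eqref{eq:comm}, we may therefore move exponentials past multipliers with an integrable error of order $g$. For $\chi,\chi'\in\cS$ this yields
\[
\norm{\Op(\chi)^*-\Op(\chi^*)}_{L^2\to L^2}+\norm{\Op(\chi)\Op(\chi')-\Op(\chi\chi')}_{L^2\to L^2}\le Cg .
\]
Assume $\epsilon=\sup|\chi|>0$ and put $h=(4\epsilon^2I-\chi^*\chi)^{1/2}$. Then $h-2\epsilon I\in\cS$. Consequently $\Op(\chi)^*\Op(\chi)+\Op(h)^*\Op(h)$ differs from $4\epsilon^2I$ by an operator of norm at most $Cg$. This proves \eqref{eq:op2}.

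\emph{Step 3: the commutator with $\cB$.}
Formula \eqref{eq:Op} also makes sense on $H^1$ for the first-order symbols $B\chi$ and $\chi B$. Differentiating it gives
\[
\cB\Op(\chi)=g^{-1}\Op(iB\chi)+\sum_jB_j\,\partial_jp_w\cdot\Op(\nabla_p\chi),
\]
and the last sum is bounded by \eqref{eq:op1}. By \eqref{eq:expansion}, the $(k,n)$ entry of $\Op(\chi)\cB-g^{-1}\Op(i\chi B)$ is
\[
\sum_{j,l}\int e^{i\zeta\cdot p_w}\bigl[\chi_\zeta^{kl}(O,gD),B_j^{ln}(w,O)\bigr]\partial_j\dd\zeta ,
\]
which is bounded by \eqref{eq:comm}. Subtracting proves \eqref{eq:op3}.
\end{proof}

\subsection{The cell problem}
The next proposition is the main step of the paper.

\begin{proposition}[Approximate corrector]\label{prop:cell}
Under Assumption~\ref{ass:hyp}, for every $\varepsilon>0$ there are $\chi,\err\in\cS$ such that
\begin{equation}\label{eq:cell}
\sL\chi+i[B,\chi]+Q=\err,\qquad\sup|\err|\le\varepsilon .
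\end{equation}
In particular, $[B,\chi]\in\cS$.
\end{proposition}

\begin{proof}
We regard $p$ and $\eta$ as parameters. All norms in this proof are taken over $\SO(d)$. Let $0<\mu\le1$.

\emph{Step 1: an a priori bound.}
Suppose that a smooth function $f:\SO(d)\to\C^{N\times N}$ satisfies
\begin{equation}\label{eq:pointwise}
\re\,(\mu f-\sL f-Q,\,f)=0\qquad\text{at every point of }\SO(d).
\end{equation}
We claim that
\begin{equation}\label{eq:apriori}
\norm{\mu f}_{L^\infty}\le C_d\sqrt\mu\,\norm{Q}_{L^\infty}.
\end{equation}
Let $\mathscr D(f)=\frac12\sum_\alpha\norm{Y_\alpha f}_{L^2}^2$. Since $Q$ is linear in $O$, \eqref{eq:eigen} gives $Q=-\kappa^{-1}\sL Q$ and $\mathscr D(Q)=\kappa\norm{Q}_{L^2}^2$. Integrating \eqref{eq:pointwise} and then integrating by parts, we find
\[
\mu\norm{f}_{L^2}^2+\mathscr D(f)=\re\int(Q,f)\dd O\le\kappa^{-1/2}\norm{Q}_{L^2}\mathscr D(f)^{1/2}.
\]
Hence $\mu\norm{f}_{L^2}^2\le(4\kappa)^{-1}\norm{Q}_{L^2}^2$. Next, \eqref{eq:pointwise} implies
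\[
\sL|f|^2\ge2\re\,(\sL f,f)\ge-2|Q||f|.
\]
The heat semigroup of $\SO(d)$ is Markov, and $e^{\sL}$ has a bounded kernel. Therefore
\[
|f|^2=e^{\sL}|f|^2-\int_0^1e^{t\sL}\sL|f|^2\dd t
\le C_d\norm{f}_{L^2}^2+2\norm{Q}_{L^\infty}\norm{f}_{L^\infty}.
\]
Thus $\norm{f}_{L^\infty}\le C_d(\norm{f}_{L^2}+\norm{Q}_{L^\infty})$, which proves \eqref{eq:apriori}.

\emph{Step 2: bounded frequencies.}
Because $B$ is real and symmetric, $\re\,(i[B,f],f)=0$ for every matrix $f$. The elliptic operator $\mu-\sL-i[B,\cdot\,]$ is therefore coercive. By the Lax--Milgram lemma and elliptic regularity, it is an isomorphism from $H^{k+2}(\SO(d))$ to $H^k(\SO(d))$ for every $k\ge0$. It depends smoothly on $(p,\eta)$, and so does its inverse. The solution $\chi_\flat$ of
\begin{equation}\label{eq:flat}
\sL\chi_\flat+i[B,\chi_\flat]+Q=\mu\chi_\flat
\end{equation}
is thus smooth in $(p,O,\eta)$. It satisfies \eqref{eq:pointwise}, and hence \eqref{eq:apriori}. This argument gives no symbol bounds as $|\eta|\to\infty$, so we use $\chi_\flat$ only for bounded $\eta$.

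\emph{Step 3: diagonal blocks at high frequency.}
Let $\eta\ne0$. By \eqref{eq:B} and (H2), $B=\sum_k\lambda_k\pi_k$ with distinct eigenvalues $\lambda_k$ and orthogonal projections $\pi_k$. These are smooth in $(z,O,\eta)$ and positively homogeneous in $\eta$, of degrees one and zero respectively. Put
\[
\Pi f=\sum_k\pi_kf\pi_k,\qquad\Pi^\perp=I-\Pi,\qquad
\sL_\infty=\Pi\sL\Pi+\Pi^\perp\sL\Pi^\perp .
\]
At each $O$, the map $\Pi$ is the orthogonal projection onto the matrices that commute with $B$. The operator $\sL_\infty$ has the same principal part as $\sL$. It is symmetric and nonpositive, and it commutes with $\Pi$. As in Step~2,
\[
\chi_0=(\mu-\sL_\infty)^{-1}\Pi Q
\]
is smooth for $\eta\ne0$. It is homogeneous of degree zero in $\eta$ and satisfies $\Pi\chi_0=\chi_0$. Hence
\begin{equation}\label{eq:chi0}
[B,\chi_0]=0,\qquad\Pi(\sL\chi_0+Q)=\mu\chi_0 .
\end{equation}
Pairing the second identity pointwise with $\chi_0=\Pi\chi_0$ gives \eqref{eq:pointwise}. So $\chi_0$ also obeys \eqref{eq:apriori}.

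\emph{Step 4: off-diagonal blocks.}
Define
\[
\chi_1=i\sum_{k\ne l}\frac{\pi_k(\sL\chi_0+Q)\pi_l}{\lambda_k-\lambda_l}.
\]
This function is smooth for $\eta\ne0$ and homogeneous of degree $-1$. It satisfies $i[B,\chi_1]=-\Pi^\perp(\sL\chi_0+Q)$. By \eqref{eq:chi0}, the sum $\chi_\sharp=\chi_0+\chi_1$ solves
\begin{equation}\label{eq:sharp}
\sL\chi_\sharp+i[B,\chi_\sharp]+Q=\mu\chi_0+\sL\chi_1 .
\end{equation}

\emph{Step 5: gluing.}
Let $\varphi\in C_c^\infty(\R^d;[0,1])$ equal one on the unit ball, and let $\varphi_\Lambda(\eta)=\varphi(\eta/\Lambda)$. Set $\chi=\varphi_\Lambda\chi_\flat+(1-\varphi_\Lambda)\chi_\sharp$. Equations \eqref{eq:flat} and \eqref{eq:sharp} contain no derivatives in $\eta$. The identity in \eqref{eq:cell} therefore holds with
\[
\err=\varphi_\Lambda\mu\chi_\flat+(1-\varphi_\Lambda)(\mu\chi_0+\sL\chi_1).
\]
All the functions constructed vanish at those $p$ where $Q(p,\cdot)=0$. By smoothness and homogeneity, $\chi,\err\in\cS$. Finally, \eqref{eq:apriori} and the homogeneity of $\chi_1$ give
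\[
\sup|\err|\le C_d\sqrt\mu\,\sup|Q|+C(K,\mu)\Lambda^{-1}.
\]
Choose first $\mu$ small and then $\Lambda$ large.
\end{proof}

\subsection{Slow variation of the energy}
The following estimate is uniform in the initial state and in the rule that determines the intensity. Where $a_t>0$, put $g_t=a_t^{-2}$. This function is locally Lipschitz in $t$, since $\cE_t$ is $C^1$.

\begin{proposition}[Slow variation]\label{prop:slow}
Under Assumption~\ref{ass:hyp}, for all $K\ge1$ and $T,\delta>0$ there is $\gamma=\gamma(K,T,\delta)\in(0,1]$ with the following property. Let $(U,\tau^*)$ be the maximal solution for any $U_0$ and $\psi$, and let $\tau\le\tau'$ be stopping times. Suppose that on $\{\tau<\infty\}$ we have $\tau'<\tau^*$, $\tau'\le\tau+T$, and
\begin{equation}\label{eq:strong}
\cE_t\le K,\qquad a_t>0,\qquad g_t+|\dot g_t|\le\gamma\qquad\text{for almost every }t\in[\tau,\tau'].
\end{equation}
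Then
\[
\PP\Bigl(\tau<\infty,\ \sup_{\tau\le t\le\tau'}|\cE_t-\cE_\tau|\ge\delta\Bigr)\le\delta .
\]
\end{proposition}

\begin{proof}
Take $\chi$ and $\err$ from Proposition~\ref{prop:cell} with $\varepsilon=\delta/(8KT)$. In this proof $C$ depends only on $K$ and $\chi$. We work on $[\tau,\tau']$ and evaluate $\Op$ at $(w(t),O_t,g_t)$. Define
\[
\cC^1_t=\frac{g_t}\kappa\sum_{i,j}(O_t)_{ij}F_{ij}(w(t)),\qquad
\cC^2_t=g_t\re\ip{\Op(\chi)V}{V}.
\]
By Lemmas~\ref{lem:production} and~\ref{lem:op}, $|\cC^1_t|+|\cC^2_t|\le C\gamma$. The processes $w$, $V$ and $g$ have finite variation. Hence the only second-order terms in It\^o's formula are those in \eqref{eq:itoO}.

\emph{Step 1: the lower-order corrector.}
Use \eqref{eq:eigen}, the identity $g_ta_t^2=1$, and the Lipschitz bound in Lemma~\ref{lem:production}. They give
\begin{equation}\label{eq:C1}
\dd\cC^1_t=\Bigl[-\sum_{i,j}(O_t)_{ij}F_{ij}(w)+b^1_t\Bigr]\dd t+\dd M^1_t,\qquad|b^1_t|\le C\gamma .
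\end{equation}
The integrands of the martingale $M^1$ are bounded by $Cg_ta_t\le C\sqrt\gamma$.

\emph{Step 2: the top-order corrector.}
Write $\partial_tV=-\cB V+f$, where $\norm{f}_0\le C$ by \eqref{eq:bounds}. Since $\cB^*=-\cB-\sum_j\partial_jB_j$,
\begin{align*}
&\ip{\Op(\chi)\partial_tV}{V}+\ip{\Op(\chi)V}{\partial_tV}\\
&\qquad=\ip{[\cB,\Op(\chi)]V}{V}+\ip{\Op(\chi)f}{V}
+\Bigl\langle\Op(\chi)V,\,f+\sum_j(\partial_jB_j)V\Bigr\rangle .
\end{align*}
By \eqref{eq:op1} and \eqref{eq:op3}, this expression multiplied by $g_t$ differs from $\ip{\Op(i[B,\chi])V}{V}$ by at most $C\gamma$.

The time dependence of $p_w$ and $g$ contributes the real part of
\[
g_t\ip{\partial_tp_w\cdot\Op(\nabla_p\chi)V}{V}+\dot g_t\ip{\Op(\chi+\eta\cdot\nabla_\eta\chi)V}{V}.
\]
These symbols belong to $\cS$, so this is bounded by $C\gamma$. The dependence on $O_t$ contributes the drift $\re\ip{\Op(\sL\chi)V}{V}$ and a martingale $M^2$ with integrands $\sqrt{g_t}\,\re\ip{\Op(Y_\alpha\chi)V}{V}$. Thus
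\begin{equation}\label{eq:C2}
\dd\cC^2_t=\bigl[\re\ip{\Op(\sL\chi+i[B,\chi])V}{V}+b^2_t\bigr]\dd t+\dd M^2_t,\qquad|b^2_t|\le C\gamma .
\end{equation}

\emph{Step 3: conclusion.}
The operator $\Op(Q)$ is multiplication by $Q(p_w,O_t)$. Add \eqref{eq:production}, \eqref{eq:C1} and \eqref{eq:C2}, and use \eqref{eq:cell}. With $M=M^1+M^2$,
\[
\dd(\cE_t+\cC^1_t+\cC^2_t)=\bigl[\re\ip{\Op(\err)V}{V}+b^1_t+b^2_t\bigr]\dd t+\dd M_t,
\qquad\dd[M]_t\le C\gamma\dd t .
\]
By \eqref{eq:op2} and $\norm{V}_0^2\le K$, the drift is at most $2\varepsilon K+C\sqrt\gamma$ in absolute value. Therefore
\[
\sup_{\tau\le t\le\tau'}|\cE_t-\cE_\tau|\le\frac\delta4+C(1+T)\sqrt\gamma+\sup_{\tau\le t\le\tau'}|M_t-M_\tau| .
\]
By Doob's inequality, the last term is at least $\delta/2$ with probability at most $C\gamma T\delta^{-2}$. Choose $\gamma$ so that $C(1+T)\sqrt\gamma\le\delta/4$ and $C\gamma T\delta^{-2}\le\delta$.
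\end{proof}

\section{Global smooth solutions}\label{sec:global}
We choose the intensity so that \eqref{eq:strong} holds, first at each energy level and then on each time interval.

Both choices use the following fact. Given positive numbers $(\gamma_n)_{n\ge0}$, there is a smooth, positive, decreasing function $G$ on $[0,\infty)$ such that
\begin{equation}\label{eq:G}
G(r)+|G'(r)|\le\gamma_n\qquad\text{whenever }r\ge n .
\end{equation}
Indeed, take $G(r)=\int_r^\infty h$, where $h$ is smooth and $0<h(r)\le\frac12e^{-r}\min_{n\le r}\gamma_n$.

\subsection{Feedback intensity}
Our main theorem gives one equation that is globally well posed for all smooth data.

\begin{theorem}[Almost sure global regularity]\label{thm:feedback}
Let $d\ge2$, let Assumption~\ref{ass:hyp} hold, and let $K_0\ge0$. There is a smooth nondecreasing function $\psi:[0,\infty)\to[0,\infty)$, vanishing on $[0,K_0]$, with the following property. For every $U_0\in H^\infty$, equation \eqref{eq:main} with $a_t=\psi(\cE(U(t)))$ has a pathwise unique smooth solution, and
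\[
\PP(\tau^*=\infty)=1 .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: choice of the feedback.}
By \eqref{eq:bounds}, there is $L_n\ge1$ such that $|\mathrm d\cE_t/\mathrm dt|\le L_n$ whenever $\cE_t\le n+2$. This constant does not depend on the intensity. Let $G$ satisfy \eqref{eq:G} with
\[
\gamma_n=L_n^{-1}\gamma(n+2,1,2^{-n}).
\]
Choose $\psi$ smooth and nondecreasing, equal to zero on $[0,K_0]$ and to $G^{-1/2}$ on $[K_0+1,\infty)$. If $n>K_0+1$ and $n\le\cE_t\le n+2$, then $g_t=G(\cE_t)$, and so
\begin{equation}\label{eq:level}
g_t+|\dot g_t|\le\gamma(n+2,1,2^{-n}).
\end{equation}

\emph{Step 2: crossing one level.}
For integers $n>\max\{K_0+1,\cE(U_0)\}$ define, with $\inf\emptyset=\infty$,
\begin{align*}
\tau_n&=\inf\{t<\tau^*:\cE_t=n+1\},\\
\tau_n'&=(\tau_n+1)\wedge\inf\{t\in[\tau_n,\tau^*):|\cE_t-(n+1)|=1\}.
\end{align*}
On $\{\tau_n<\infty\}$ we have $\tau_n'<\tau^*$ by \eqref{eq:alternative}, and \eqref{eq:level} holds on $[\tau_n,\tau_n']$. If $\tau_{n+1}\le\tau_n+1<\infty$, then $|\cE_{\tau_n'}-\cE_{\tau_n}|=1$. Proposition~\ref{prop:slow} therefore gives
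\begin{equation}\label{eq:crossing}
\PP(\tau_{n+1}\le\tau_n+1<\infty)\le2^{-n}.
\end{equation}

\emph{Step 3: non-explosion.}
On $\{\tau^*<\infty\}$, \eqref{eq:alternative} shows that $(\tau_n)$ is an increasing sequence bounded by $\tau^*$. Its increments tend to zero, so the event in \eqref{eq:crossing} occurs for all large $n$. By the Borel--Cantelli lemma, this has probability zero.
\end{proof}

\subsection{Prescribed intensity}
For linear noise, the same estimate gives regularity with high probability, uniformly over bounded sets of data.

\begin{theorem}[Linear transport noise]\label{thm:linear}
Let $d\ge2$, let Assumption~\ref{ass:hyp} hold, and let $K\ge1$ and $0<\delta<1$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item For every $T>0$ there is $\sigma_0$ such that, if $a_t\equiv\sigma\ge\sigma_0$ and $U_0\in H^\infty$ satisfies $\cE(U_0)\le K$, then
\[
\PP\Bigl(\tau^*>T,\ \sup_{t\le T}|\cE_t-\cE_0|\le\delta\Bigr)\ge1-\delta .
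\]
\item There is a smooth, increasing, deterministic function $\sigma$ such that, if $a_t=\sigma(t)$ and $U_0\in H^\infty$ satisfies $\cE(U_0)\le K$, then
\[
\PP\Bigl(\tau^*=\infty,\ \sup_{t\ge0}|\cE_t-\cE_0|\le\delta\Bigr)\ge1-\delta .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\vartheta=\inf\{t<\tau^*:|\cE_t-\cE_0|=\delta\}$. By \eqref{eq:alternative}, either $\vartheta<\tau^*$ or $\vartheta=\tau^*=\infty$. For (a), take $\sigma_0=\gamma(K+1,T,\delta)^{-1/2}$ and apply Proposition~\ref{prop:slow} on $[0,T\wedge\vartheta]$.

For (b), put $\delta_n=2^{-n-1}\delta$. Let $G$ satisfy \eqref{eq:G} with $\gamma_n=\gamma(K+1,1,\delta_n)$, and set $\sigma=G^{-1/2}$. For each $n\ge0$, apply Proposition~\ref{prop:slow} with $\tau=n$ and $\tau'=(n+1)\wedge\vartheta$ on $\{\vartheta>n\}$, and with $\tau=\tau'=\infty$ elsewhere. Outside an event of probability at most $\sum_n\delta_n=\delta$, the energy changes by less than $\delta_n$ on the $n$th interval for every $n$. Then $|\cE_t-\cE_0|$ never reaches $\delta$, so $\vartheta=\tau^*=\infty$.
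\end{proof}

\section{Hyperbolic models}\label{sec:models}
We verify Assumption~\ref{ass:hyp} for gas dynamics and for some related systems. We first note that the noise does not increase the speed at which a disturbance spreads away from the origin.

\begin{lemma}[Finite propagation]\label{lem:speed}
Let $c_0$ be the largest spectral radius of $A(0,\xi)$ over $|\xi|=1$. If $U_0$ is supported in $\{|x|\le R\}$, then $U(t)$ and $w(t)$ are supported in $\{|x|\le R+c_0t\}$ for $t<\tau^*$.
\end{lemma}

\begin{proof}
Fix a path and a compact subinterval of $[0,\tau^*)$. There $w$ and $\nabla w$ are bounded, so
\[
\Bigl|\partial_tw+\sum_{i,j}O_{ij}A_i(0)\partial_jw\Bigr|\le C|w|.
\]
For every unit vector $\nu$ we have $|S(0)A(0,O\nu)w\cdot w|\le c_0\,S(0)w\cdot w$. Let $e(t)$ be the integral of $S(0)w\cdot w$ over a ball whose radius decreases at speed $c_0$. The boundary term in $\dot e$ is nonpositive, so $\dot e\le Ce$. If the initial ball does not meet the support of $U_0$, then $e=0$. This proves the claim for $w$. Balls centered at the origin are invariant under rotation, so it holds for $U$ too.
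\end{proof}

\begin{remark}[Compactly supported noise]
For data as in Lemma~\ref{lem:speed}, the growth of $X_\alpha x$ at infinity plays no role on $[0,T]$. Multiply these fields by a radial cutoff equal to one on $\{|x|\le R+c_0T+1\}$. The new fields are smooth, compactly supported and divergence free. The solution in Theorem~\ref{thm:linear}(a) also solves the equation driven by them up to time $T\wedge\tau^*$.
\end{remark}

\subsection{The compressible Euler equations}
Let $P\in C^\infty((0,\infty)\times\R)$ satisfy $c^2:=\partial_\rho P>0$. Let the specific internal energy $e(\rho,\varsigma)$ satisfy $\rho^2\partial_\rho e=P$. We normalize the state at infinity to $(\rho,u,\varsigma)=(1,0,0)$ and use the unknown
\[
U=(q,u,\varsigma)\in\R^{d+2},\qquad q=\log\rho .
\]
Then $U_0\in H^\infty$ exactly when $\rho_0>0$ and $(\rho_0-1,u_0,\varsigma_0)\in H^\infty$.

\begin{proposition}[Gas dynamics]\label{prop:euler}
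For $d\ge2$, system \eqref{eq:euler} has the form \eqref{eq:main} and satisfies Assumption~\ref{ass:hyp}. Hence Theorems~\ref{thm:feedback} and~\ref{thm:linear} apply. In particular, with the feedback intensity, every $U_0\in H^\infty$ almost surely has a global smooth solution, whose density is bounded above and away from zero on bounded time intervals. If $U_0$ has compact support, then for any intensity the integrals
\[
\int(\rho-1)\dd x,\quad\int\rho u\dd x,\quad
\int\Bigl(\tfrac12\rho|u|^2+\rho e(\rho,\varsigma)-e(1,0)\Bigr)\dd x,\quad\int\rho\varsigma\dd x
\]
are almost surely constant on $[0,\tau^*)$.
\end{proposition}

\begin{proof}
\emph{Hyperbolic structure.}
By the Stratonovich chain rule, the noise keeps its form under a smooth change of unknown. Put $b=\rho^{-1}\partial_\varsigma P$. For smooth solutions, \eqref{eq:euler} is equivalent to \eqref{eq:main} with
\[
A(U,\xi)(\tilde q,\tilde u,\tilde\varsigma)
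=(u\cdot\xi)(\tilde q,\tilde u,\tilde\varsigma)+\bigl(\xi\cdot\tilde u,\ (c^2\tilde q+b\tilde\varsigma)\xi,\ 0\bigr).
\]
Let $\tilde h=(c^2\tilde q+b\tilde\varsigma)/c$. In the coordinates $(\tilde h,\tilde u,\tilde\varsigma)$, the second term is the symmetric map
\[
(\tilde h,\tilde u,\tilde\varsigma)\longmapsto(c\,\xi\cdot\tilde u,\ c\,\tilde h\,\xi,\ 0).
\]
So (H1) holds, with $S(U)$ the matrix of the form $\tilde h^2+|\tilde u|^2+\tilde\varsigma^2$. The eigenvalues are $u\cdot\xi$, of multiplicity $d$, and the simple eigenvalues $u\cdot\xi\pm c|\xi|$. This is (H2). A bound on $\cE$ bounds $\norm{\log\rho}_{L^\infty}$, which gives the statement on the density.

\emph{Conservation laws.}
Each of the four densities $H(U)$ has a flux $J(U)$ with $DH\,A_i=DJ_i$. By \eqref{eq:w},
\begin{equation}\label{eq:conservation}
\partial_tH(w)+\Div\bigl(O_t^{\mathsf T}J(w)\bigr)=0 .
\end{equation}
Integrate in space, using Lemma~\ref{lem:speed} and $\int H(U)\dd x=\int H(w)\dd y$.
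\end{proof}

\subsection{Shallow water and scalar conservation laws}
Dropping $\varsigma$ from the preceding computation gives the barotropic Euler equations. For $d=2$ and $P(\rho)=\rho^2/2$, these are the shallow water equations. For a scalar law $\partial_tU+\Div f(U)=0$ with smooth flux, Assumption~\ref{ass:hyp} holds with $S=1$. Theorems~\ref{thm:feedback} and~\ref{thm:linear} apply to all these equations, and to every symmetrizable strictly hyperbolic system of the form \eqref{eq:main}.

The restriction $d\ge2$ is essential. On the line, divergence-free fields are constant, and the corresponding noise only translates the deterministic solution.

\appendix
\section{Obstructions for prescribed intensities}\label{sec:obstruction}
This appendix shows that Theorem~\ref{thm:linear} cannot be strengthened to the conclusion of Theorem~\ref{thm:feedback}. The first result adapts the argument of Sideris \cite{Sid} to the rotating frame.

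\begin{proposition}[Breakdown with positive probability]\label{prop:sideris}
In the setting of Proposition~\ref{prop:euler}, assume that $P(\cdot,0)$ is convex. There is a compactly supported $U_0\in H^\infty$ such that $\PP(\tau^*\le1)>0$ for every prescribed intensity.
\end{proposition}

\begin{proof}
Take $\rho_0=1$, $\varsigma_0=0$, and $u_0$ supported in the unit ball. Let $\rho,u,\varsigma$ denote the unknowns in the rotating frame. Then $\varsigma=0$ for $t<\tau^*$. Conservation of mass and convexity give $\int(P(\rho,0)-P(1,0))\dd y\ge0$. Put $\mathcal M(t)=\int\rho u\cdot y\dd y$. By \eqref{eq:conservation} for the momentum,
\[
\dot{\mathcal M}=\int\rho\,u\cdot O_tu\dd y+\Tr(O_t)\int\bigl(P(\rho,0)-P(1,0)\bigr)\dd y .
\]
Let $\Gamma=\omega_d(1+c_0)^{d+2}$, where $\omega_d$ is the volume of the unit ball. Lemma~\ref{lem:speed}, conservation of mass and the Cauchy--Schwarz inequality give $\mathcal M^2\le\Gamma\int\rho|u|^2\dd y$ for $t\le1$.

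The process $O$ is a deterministic time change of Brownian motion on $\SO(d)$. With positive probability, it therefore stays within operator-norm distance $\frac12$ of $I$ during $[0,1]$. On this event $\dot{\mathcal M}\ge\mathcal M^2/(2\Gamma)$ for $t<1\wedge\tau^*$. Choose $u_0$ with $\mathcal M(0)>2\Gamma$. Then $\mathcal M$ cannot remain finite on $[0,1]$, so $\tau^*\le1$ on this event.
\end{proof}

The second result shows that, in general, a constant intensity only delays breakdown.

\begin{proposition}[Burgers equation with constant intensity]\label{prop:burgers}
Let $m=1$, $A(z,\xi)=z\xi_1$, and $a_t\equiv\sigma>0$. Then $\tau^*<\infty$ almost surely for every nonzero $U_0\in H^\infty$.
\end{proposition}

\begin{proof}
The characteristic flow of \eqref{eq:w} is $y\mapsto y+U_0(y)\int_0^tO_r^{\mathsf T}e_1\dd r$. Choose $y_0$ with $\nabla U_0(y_0)\ne0$, and put $f(O)=e_1\cdot O\nabla U_0(y_0)$. The Jacobian of the flow at $y_0$ is $1+\int_0^tf(O_r)\dd r$, and it is positive for $t<\tau^*$. By \eqref{eq:eigen} and \eqref{eq:itoO},
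\[
\kappa\sigma^2\int_0^tf(O_r)\dd r=f(I)-f(O_t)+M_t,\qquad
[M]_t=\sigma^2\int_0^t\sum_\alpha|Y_\alpha f(O_r)|^2\dd r .
\]
Since $f$ is not constant, ergodicity of $O$ gives $[M]_\infty=\infty$ almost surely. Hence $\liminf_{t\to\infty}M_t=-\infty$, and the Jacobian reaches zero in finite time.
\end{proof}

\end{document}
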